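\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[boxruled,linesnumbered,noline]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\mcenter}{{\sf MatCenter}}
\newcommand{\rmcenter}{{\sf Robust-MatCenter}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\Bid}{\mathrm{Bid}}
\newcommand{\Pay}{\mathrm{Pay}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\tp}{\mathrm{top}}

\begin{document}

\title{Matroid Center Problems with Demands, Outliers\\ and Arbitrary Service Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In matroid clustering, we are given clients and facilities in a metric space, and we must open a set of facilities that is independent in a given matroid. The center, median, means and ordered objectives have so far been treated by separate algorithms. We show that one combinatorial algorithm, an ascending auction, handles all of them with the same factor $\kappa=2+\sqrt5<4.237$. Our results are as follows.
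\begin{enumerate}
\item Let every client have its own arbitrary nondecreasing service cost function, and let facilities have opening costs. We find a solution whose total cost, once distances are divided by $\kappa$, is at most $1+\epsilon$ times the optimum. This gives a $(\kappa+\epsilon)$-approximation for every $\ell_q$ norm and every ordered norm of the service distances. The previous factor for ordered norms was $19.8$.
\item We give a $\kappa$-approximation for matroid center with both demands and outliers, where the previous factor was $9$. We obtain the optimal factor $3$ when there are two demand values, and when the demands are powers of two.
\item Every point of the matroid polytope can be rounded to a random independent set so that, for all balls simultaneously, the $\kappa$-fold expansion of a ball contains an open facility with probability at least the fractional opening of the ball, capped at one.
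\end{enumerate}
\end{abstract}

\section{Introduction}
\label{sec:intro}

The $k$-center problem asks for $k$ points of a metric space such that the largest distance from a point to its nearest center is as small as possible. Its best possible approximation ratio is $2$ unless ${\rm P}={\rm NP}$ \cite{gonzalez,hs}. Chen, Li, Liang and Wang \cite{cllw} replaced the bound on the number of centers by a matroid constraint. This models, for example, a network with several types of servers and a separate quota for each type.

We work in the following setting. There is a set $C$ of clients, a set $F$ of facilities and a rational metric $d$ on $C\cup F$. The case $C=F$ is allowed. A matroid $\calM=(F,\calI)$ of rank $k\ge1$ is given by an independence oracle, and a solution is a set $S\in\calI$. We write $d(v,S)=\min_{i\in S}d(v,i)$, with $d(v,\emptyset)=\infty$. The {\em matroid center} problem, \mcenter, minimizes $\max_{v\in C}d(v,S)$. In its outlier version, \rmcenter, the maximum is taken over only $p$ clients of our choice. In the {\em demand} version of either problem, client $v$ has a demand $r(v)>0$ and its service cost is $r(v)d(v,S)$.

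Chen et al.\ gave a $3$-approximation for \mcenter\ and a $7$-approximation for \rmcenter. They asked whether demands and outliers can be handled together, which was open even under a cardinality constraint. They also pointed out a link with the {\em matroid median} problem \cite{kknss}, which minimizes $\sum_v d(v,S)$: an algorithm for sums of large powers of the distances yields one for the maximum. It is natural to ask how far this link goes. Is there one algorithm, with one small constant, for every way of charging a client for its distance?

To make the question precise, let each facility $i$ have an opening cost $c_i\ge0$, and let each client $v$ have a nondecreasing function $f_v:[0,\infty]\to[0,\infty]$. The {\em matroid clustering} problem is to find $S\in\calI$ minimizing
\begin{equation}\label{eq:cost}
\cost(S)=c(S)+\sum_{v\in C}f_v(d(v,S)),
\end{equation}
where $c(S)=\sum_{i\in S}c_i$. Linear functions give matroid median, and quadratic functions give matroid means. Step functions express demands and outliers, and the value $\infty$ expresses a hard limit on a client's distance. With step functions it is NP-hard to decide whether the optimum is zero, so some stretch of the distances is unavoidable.

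\subsection{Our Results}

Throughout the paper, $\kappa=2+\sqrt5$. Our main result is that a stretch of $\kappa$ is enough for all cost functions. In time polynomial in the input size and $1/\epsilon$, we find $S\in\calI$ with
\[
c(S)+\sum_{v\in C}f_v\bigl(d(v,S)/\kappa\bigr)\le(1+\epsilon)\min_{O\in\calI}\cost(O)
\]
(Theorem~\ref{thm:main}). The functions need not be convex, continuous or related to each other. The algorithm is deterministic and solves no linear program. Table~\ref{tab:results} compares its consequences with the best earlier bounds that we know.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\hline
Problem, under a matroid constraint & Earlier factor & This paper\\
\hline
Center with demands and outliers & $9$ \cite{bccn} & $\kappa$\\
\quad with two demands, or powers of two & & $3$ (optimal)\\
Ordered median & $19.8$ \cite{dz} & $\kappa+\epsilon$\\
$\ell_q$ norm of the distances & $16$ \cite{vy}; $7.081$ for $q=1$ \cite{kls} & $\kappa+\epsilon$\\
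Median with distance limits (limit, cost) & $(21,12)$ or $(36,8)$ \cite{bc} & $(\kappa,\kappa+\epsilon)$\\
\hline
\end{tabular}
\caption{\footnotesize Approximation factors. Here $\kappa=2+\sqrt5<4.237$.}
\label{tab:results}
\end{table}

For the demand version of \rmcenter\ there is no loss in $\epsilon$, and the number of outliers is respected exactly (Theorem~\ref{thm:center}). No factor below $3$ is possible unless ${\rm P}={\rm NP}$, even with unit demands \cite{ckmn,cllw}. We attain $3$ for two demand values and for well separated demands (Theorem~\ref{thm:three}). We do not attain $3$ for arbitrary demands.

The guarantee of the auction also holds against fractional solutions. From this we derive a rounding theorem for the matroid polytope that treats all clients and all radii at once (Theorem~\ref{thm:lottery}).

The earlier algorithms in Table~\ref{tab:results} round a linear program. They group the clients around representatives, until the remaining constraints are simple enough to be intersected with the matroid. A client is then served through a chain of representatives, and every link adds to its distance. Our algorithm forms no groups. Clients that are badly served bid for nearby facilities, and a facility opens when its bids beat the price of the facility it would displace. The matroid enters the analysis only through the fact that these displacement prices never fall. The main step is to show that the payments made at different times by the clients around one facility were all on offer to it at a single moment.

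\subsection{Related Work}

Plesn\'ik \cite{plesnik} studied $k$-center with demands, which is now also called priority $k$-center. Charikar et al.\ \cite{ckmn} introduced the outlier version. The factor for \rmcenter\ with unit demands was brought down to $3$ by Harris et al.\ \cite{hpst} and by Chakrabarty and Negahbani \cite{cn}, and Anegg et al.\ \cite{avz} gave a greedy $5$-approximation. Bajpai et al.\ \cite{bccn} answered the question of Chen et al.\ with a $9$-approximation for demands and outliers, also under a matroid constraint. Theirs is the closest earlier work. For a cardinality constraint, Chekuri and Song \cite{cs} improved the factor to $1+3\sqrt3\approx6.196$. Both papers obtain better factors for a cardinality constraint and few distinct demands. Theorem~\ref{thm:center} improves the bound of $1+3\sqrt3$ as a special case. Guarantees on the coverage probability of each client were introduced in \cite{hpst}.

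For matroid median, the first constant factor is due to Krishnaswamy et al.\ \cite{kknss}. It was improved to $8$ by Swamy \cite{swamy} and to $7.081$ by Krishnaswamy, Li and Sandeep \cite{kls}. Much better factors have recently been obtained for $k$-median \cite{cglss,bghlww,openai}. These algorithms open a few extra facilities and remove them afterwards, a step that uses the cardinality constraint.

Several ingredients of our algorithm are borrowed. Paying for facilities out of client budgets is the primal-dual method of Jain and Vazirani \cite{jv}, and scanning clients by increasing radius goes back to \cite{plesnik}. Ascending auctions are classical \cite{kc,bertsekas}; see \cite{hk} for a recent use in matroid intersection. We fix the price of an element when it enters, and exchange it for the cheapest element of a circuit. This rule, and the fact that the resulting thresholds only grow, are familiar from streaming and online submodular maximization \cite{ck,bfs}. The new ingredients are the compatibility condition of Section~\ref{sec:compatible} and the charging argument of Lemma~\ref{lem:load}.

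\section{The Matroid Covering Problem}
\label{sec:cover}

In this section we solve a covering problem to which all our other problems reduce. We delete the loops of $\calM$, since they belong to no solution. For $X\subseteq F$, let $\spn(X)$ be the set of facilities whose addition does not increase the rank of $X$. Let $P(\calM)$ be the convex hull of the indicator vectors of independent sets. Every $y\in P(\calM)$ satisfies $y(X):=\sum_{i\in X}y_i\le\mathrm{rank}(X)$ for all $X\subseteq F$. See \cite{schrijver} for these basic facts. We write $x^+$ for $\max\{x,0\}$.

\subsection{Compatible Requests}
\label{sec:compatible}

A {\em request} $j$ consists of two sets $B_j\subseteq N_j\subseteq F$ and a weight $w_j\ge0$. A set $S$ {\em satisfies} $j$ if $S\cap N_j\ne\emptyset$. Our solution is measured with the larger sets $N_j$, and it is compared with fractional solutions that are measured with the smaller sets $B_j$:
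\[
\val(S)=c(S)+\sum_{j:\,S\cap N_j=\emptyset}w_j,
\qquad
\lp(y)=\sum_{i\in F}c_iy_i+\sum_jw_j\bigl(1-y(B_j)\bigr)^+.
\]
A sequence of requests $1,\ldots,n$ is {\em compatible} if the following two conditions hold whenever $h<j$ and $B_h\cap B_j\neq\emptyset$:
\begin{enumerate}
\item[(C1)] $B_h\subseteq N_j$;
\item[(C2)] $B_j\subseteq N_h$ or $N_h\subseteq N_j$.
\end{enumerate}
Deleting a request, or replacing it by several consecutive copies, keeps a sequence compatible.

Let $\B(v,\rho)=\{i\in F:d(v,i)\le\rho\}$. The {\em ball request} with center $v$, radius $\rho$ and stretch $\sigma\geq 1$ has $B=\B(v,\rho)$ and $N=\B(v,\sigma\rho)$.

\begin{lemma}\label{lem:balls}
Ball requests, ordered by nondecreasing radius, are compatible in each of the following cases:
\begin{enumerate}
\item[(a)] the stretch is $\kappa$;
\item[(b)] the stretch is $3$, and any two distinct radii differ by a factor of at least $2$.
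\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the stretch. Consider requests $h<j$ with centers $u,v$ and radii $\rho_h\le\rho_j$, and suppose that $B_h\cap B_j\ne\emptyset$. Then $d(u,v)\le\rho_h+\rho_j$. Every facility of $B_h$ is within $\rho_j+2\rho_h\le3\rho_j$ of $v$, which proves (C1). In the same way,
\begin{align}
B_j\subseteq N_h&\quad\text{if}\quad \rho_h+2\rho_j\le\sigma\rho_h,\label{eq:close}\\
N_h\subseteq N_j&\quad\text{if}\quad \rho_j+(1+\sigma)\rho_h\le\sigma\rho_j.\label{eq:far}
\end{align}
For (a), let $\varphi=(1+\sqrt5)/2$, so that $\kappa=1+2\varphi$ and $1+\varphi=\varphi^2$. If $\rho_j\le\varphi\rho_h$, then (\ref{eq:close}) applies. Otherwise $(1+\kappa)\rho_h=2\varphi^2\rho_h\le2\varphi\rho_j$, and (\ref{eq:far}) applies. For (b), we use (\ref{eq:close}) if $\rho_h=\rho_j$ and (\ref{eq:far}) if $2\rho_h\le\rho_j$.
\end{proof}

Although $\kappa$ is irrational, an inequality $a\le\kappa b$ between nonnegative rationals is easy to test: it says that $a\le 2b$ or $(a-2b)^2\le5b^2$.

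\subsection{An Auction for Unit Weights}

We first assume that all weights are $1$ and all opening costs are integers. The algorithm maintains an independent set $S$. Each $s\in S$ has a positive integer {\em price} $\pi(s)$ and a set $\Pay(s)$ of requests that paid for it. Both are fixed when $s$ enters $S$ and are discarded when it leaves.

For an integer $t\ge1$, let $S_t=\{s\in S:\pi(s)\ge t\}$. The {\em threshold} of a facility $i$ is
\[
\theta(i)=\bigl|\{t\ge1:i\in\spn(S_t)\}\bigr|.
\]
For $i\notin S$ this has a simple meaning. If $S\cup\{i\}$ is independent, then $\theta(i)=0$. Otherwise $S\cup\{i\}$ contains a unique circuit, and $i\in\spn(S_t)$ exactly when the rest of that circuit lies in $S_t$. Hence $\theta(i)$ is the smallest price in the rest of the circuit.

In each round of Algorithm~\ref{alg:auction}, the unsatisfied requests are scanned in order, and each bids one unit on every facility of its set $B_j$. The scan stops as soon as some facility has received more than its opening cost plus its threshold. That facility is bought.

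\begin{algorithm}[t]
\caption{Algorithm for compatible requests $1,\ldots,n$ of unit weight}\label{alg:auction}
$S\leftarrow\emptyset$.

\While{true}{
Compute $\theta(i)$ for all $i\in F$. For $0\le m\le n$, let $\Bid(i,m)=\{j\le m: i\in B_j,\ S\cap N_j=\emptyset\}$.

If $|\Bid(i,n)|\le c_i+\theta(i)$ for all $i\in F$, then return $S$.

Let $m$ be the smallest index such that $|\Bid(i,m)|>c_i+\theta(i)$ for some $i$, and pick such an $i$.

Set $\pi(i)\leftarrow\theta(i)+1$ and $\Pay(i)\leftarrow\Bid(i,m)$.

If $S\cup\{i\}$ contains a circuit, remove from $S$ a facility of smallest price among the members of this circuit other than $i$.

Add $i$ to $S$.
}
\end{algorithm}

We call $m$ the {\em cutoff} of the round, and we define the cutoff of the last round to be $n$. Raising $m$ by one adds at most one bid to each facility. Therefore, in every round,
\begin{equation}\label{eq:cutoff}
|\Bid(o,m)|\le c_o+\theta(o)+1\qquad\text{for all }o\in F,
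\end{equation}
where $m$ is the cutoff. Equality holds for the facility $i$ that is bought, so
\begin{equation}\label{eq:pay}
|\Pay(i)|=c_i+\pi(i).
\end{equation}
This facility is not already in $S$, because it lies in $B_j\subseteq N_j$ for an unsatisfied request $j$.

\begin{lemma}\label{lem:rounds}
At all times, $S$ is independent and the sets $\Pay(s)$, $s\in S$, are pairwise disjoint. The algorithm stops after at most $n+1$ rounds.
\end{lemma}

\begin{proof}
Line 7 breaks the only circuit, so $S$ stays independent. A request in $\Pay(s)$ is satisfied as long as $s\in S$, and so it does not bid during that time. This gives disjointness. By (\ref{eq:pay}), the total price $\pi(S)=\sum_{s\in S}\pi(s)$ is thus at most $n$.

When $i$ is bought, either nothing is removed and $\pi(i)=1$, or a facility of price $\theta(i)=\pi(i)-1$ is removed. In both cases $\pi(S)$ grows by exactly one.
\end{proof}

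\begin{lemma}\label{lem:threshold}
No threshold ever decreases. Moreover, $\sum_{i\in F}y_i\theta(i)\le\pi(S)$ for every $y\in P(\calM)$.
\end{lemma}

\begin{proof}
It suffices for the first claim to show that $\spn(S_t)$ never shrinks. Suppose that buying $i$ removes $s$. If $\pi(s)<t$, then $S_t$ loses no element. If $\pi(s)\ge t$, then all other members of the circuit, including $i$, have price at least $t$. They belong to the new $S_t$, which therefore spans $s$.

For the second claim,
\[
\sum_{i\in F}y_i\theta(i)=\sum_{t\ge1}y\bigl(\spn(S_t)\bigr)\le\sum_{t\ge1}|S_t|=\pi(S).\qedhere
\]
\end{proof}

From now on, $S$, $\pi$ and $\theta$ refer to the final state unless we say otherwise. Call a request {\em charged} if it is not satisfied by $S$, or if it belongs to $\Pay(s)$ for some $s\in S$. Let $A$ be the set of charged requests. By Lemma~\ref{lem:rounds} and (\ref{eq:pay}),
\begin{equation}\label{eq:charged}
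|A|=\val(S)+\pi(S).
\end{equation}

The charged requests that contain a given facility may have paid for different facilities in different rounds. Each round is bounded by (\ref{eq:cutoff}), but we cannot afford to add these bounds. The next lemma shows that the earliest of these rounds accounts for all of them.

\begin{lemma}\label{lem:load}
For every $o\in F$, the set $K_o=\{j\in A:o\in B_j\}$ satisfies $|K_o|\le c_o+\theta(o)+1$.
\end{lemma}

\begin{proof}
We give each $j\in A$ a round $\tau(j)$. If $j\in\Pay(s)$ with $s\in S$, then $\tau(j)$ is the round in which $s$ was bought for the last time. If $j$ is not satisfied by $S$, then $\tau(j)$ is the last round. In either case, $j$ is unsatisfied at the start of round $\tau(j)$, and its index is at most the cutoff of that round.

Assume $K_o\neq\emptyset$. Choose $j\in K_o$ with the smallest $\tau(j)$, and let $m$ be the cutoff of round $\tau(j)$. We claim that every $h\in K_o$ belongs to $\Bid(o,m)$ in this round. We distinguish two cases.
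\begin{enumerate}
\item $\tau(h)=\tau(j)$. Then $h$ is unsatisfied at the start of the round and $h\le m$, as just observed.
\item $\tau(h)>\tau(j)$. Then $\tau(j)$ is not the last round. So $j$ paid for a facility $s\in B_j$ that stays open from round $\tau(j)$ to the end. Since $h$ is unsatisfied at the start of the later round $\tau(h)$, we have $s\notin N_h$. Hence
\[
B_j\not\subseteq N_h.
\]
The sets $B_h$ and $B_j$ share the facility $o$, so the compatibility conditions apply to this pair. If $j<h$, then (C1) would give $B_j\subseteq N_h$. Thus $h<j\le m$, and now (C2) gives $N_h\subseteq N_j$. At the start of round $\tau(j)$ no facility of $N_j$ is open. Hence none of $N_h$ is open either, and $h$ is unsatisfied.
\end{enumerate}
This proves the claim. By (\ref{eq:cutoff}), $|K_o|$ is at most $c_o+1$ plus the threshold of $o$ in round $\tau(j)$. By Lemma~\ref{lem:threshold}, that threshold is at most $\theta(o)$.
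\end{proof}

\begin{theorem}\label{thm:unit}
Given $n$ compatible requests of unit weight and nonnegative integer opening costs, Algorithm~\ref{alg:auction} runs in polynomial time and returns $S\in\calI$ with $\val(S)\le\lp(y)+k$ for every $y\in P(\calM)$.
\end{theorem}

\begin{proof}
The running time follows from Lemma~\ref{lem:rounds}, since thresholds and circuits can be computed with polynomially many oracle calls. Every request satisfies $1\le y(B_j)+(1-y(B_j))^+$. We sum this over $A$, and then apply Lemmas~\ref{lem:load} and~\ref{lem:threshold} and the bound $y(F)\le k$:
\begin{align*}
|A|&\le\sum_{o\in F}y_o|K_o|+\sum_{j\in A}\bigl(1-y(B_j)\bigr)^+\\
&\le\sum_{o\in F}y_o\bigl(c_o+\theta(o)+1\bigr)+\sum_{j=1}^n\bigl(1-y(B_j)\bigr)^+\\
&\le\lp(y)+\pi(S)+k.
\end{align*}
The theorem follows from (\ref{eq:charged}).
\end{proof}

\subsection{Dealing with Weights}

Scaling allows arbitrary weights and makes the additive error as small as we like.

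\begin{theorem}\label{thm:weighted}
Suppose we are given $n$ compatible requests with rational weights of total $W$, rational opening costs, and a rational $\eta>0$. In time polynomial in the input size and $W/\eta$, we can find $S\in\calI$ with $\val(S)\le\lp(y)+\eta$ for every $y\in P(\calM)$.
\end{theorem}

\begin{proof}
Let $\delta=\eta/(n+2k)$. Replace request $j$ by $\lfloor w_j/\delta\rfloor$ consecutive copies of unit weight, and replace $c_i$ by $\lceil c_i/\delta\rceil$. The new sequence is compatible and has at most $(n+2k)W/\eta$ requests. Write $\val'$ and $\lp'$ for its objective functions. Then
\[
\val(S)\le\delta\val'(S)+n\delta
\qquad\text{and}\qquad
\delta\lp'(y)\le\lp(y)+k\delta,
\]
where the second inequality uses $y(F)\le k$. By Theorem~\ref{thm:unit}, the output of Algorithm~\ref{alg:auction} on the new instance satisfies $\val(S)\le\lp(y)+(n+2k)\delta$.
\end{proof}

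\section{The Matroid Center Problem with Demands and Outliers}
\label{sec:center}

In this section there are no opening costs, except in the proof of Theorem~\ref{thm:lottery}. In the demand version of \rmcenter, we seek the smallest $\lambda$ for which some $S\in\calI$ has $r(v)d(v,S)\le\lambda$ for at least $p\ge1$ clients $v$. The optimum $\opt$ is one of the numbers $r(v)d(v,i)$. We try all of them and keep the best solution, so we may assume that $\opt$ is known. Let $\rho_v=\opt/r(v)$ and $B_v=\B(v,\rho_v)$.

\subsection{A $(2+\sqrt5)$-Approximation}

\begin{theorem}\label{thm:center}
There is a deterministic polynomial time $\kappa$-approximation for the demand version of \rmcenter.
\end{theorem}

\begin{proof}
For each client $v$, create a ball request with center $v$, radius $\rho_v$, stretch $\kappa$ and weight $1$. In order of radius, these requests are compatible by Lemma~\ref{lem:balls}(a). The indicator vector $y$ of an optimal solution has $\lp(y)\le|C|-p$.

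Theorem~\ref{thm:weighted} with $\eta=1/2$ returns $S\in\calI$ with $\val(S)\le|C|-p+1/2$. Since $\val(S)$ is an integer, at least $p$ requests are satisfied. Each of the corresponding clients has $r(v)d(v,S)\le\kappa\,\opt$.
\end{proof}

\subsection{A $3$-Approximation for Separated Demands}

When the demands are powers of two, Lemma~\ref{lem:balls}(b) lets us use stretch $3$ in the proof above. We now show that one gap between demands may be arbitrary, which covers all instances with two demand values. For this we first filter the clients of largest demand, as is done for unit demands in \cite{hpst,cn}.

\begin{theorem}\label{thm:three}
Let the distinct demands be $r_1>r_2>\cdots>r_t$, and suppose that $r_a\ge2r_{a+1}$ for $2\le a<t$. Then the demand version of \rmcenter\ has a deterministic polynomial time $3$-approximation.
\end{theorem}

\begin{proof}
Find $y\in P(\calM)$ maximizing $\sum_vz_v$, where $z_v=\min\{1,y(B_v)\}$. This is a linear program that can be solved in polynomial time with the independence oracle \cite{schrijver}. Its value is at least $p$.

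Scan the clients of demand $r_1$ in nonincreasing order of $z_v$. When we meet a client $v$ that is not yet assigned, we call it a {\em head}. We assign to it $v$ itself and every unassigned client $u$ of demand $r_1$ with $B_u\cap B_v\ne\emptyset$. The balls of the heads are pairwise disjoint, and $z_u\le z_v$ whenever $u$ is assigned to $v$.

For each head $v$, create a request with $B=N=B_v$ whose weight is the number of clients assigned to $v$. For each client $v$ of demand less than $r_1$, create a ball request of radius $\rho_v$, stretch $3$ and weight $1$. Put the heads first, and order the other requests by radius.

We check that this sequence is compatible. The balls of two heads are disjoint. Two requests that are not heads satisfy (C1) and (C2) by Lemma~\ref{lem:balls}(b). Finally, suppose that the ball of a head $h$ meets that of a later request $j$. The head has the smaller radius, so $N_h=B_h\subseteq N_j$. This gives both conditions.

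We have $\lp(y)\le\sum_{v\in C}(1-z_v)\le|C|-p$. As before, Theorem~\ref{thm:weighted} with $\eta=1/2$ satisfies requests of total weight at least $p$. If a head $v$ is satisfied, then $B_v$ contains an open facility, which is within $3\rho_u$ of every client $u$ assigned to $v$. Hence at least $p$ clients have service cost at most $3\,\opt$.
\end{proof}

\subsection{Rounding All Balls at Once}

Theorem~\ref{thm:weighted} holds for every choice of weights. By duality, it yields one distribution that is good for every ball.

\begin{theorem}\label{thm:lottery}
Let $y\in P(\calM)$ be rational and let $0<\epsilon\le1$. In time polynomial in the input size and $1/\epsilon$, we can compute a distribution over independent sets $S$ such that
\begin{align*}
\Pr[d(v,S)\le\kappa\rho]&\ge\min\{1,y(\B(v,\rho))\}-\epsilon&&\text{for all }v\in C,\ \rho\ge0,\\
\Pr[i\in S]&\le y_i+\epsilon&&\text{for all }i\in F.
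\end{align*}
A distribution satisfying these inequalities with $\epsilon=0$ also exists.
\end{theorem}

\begin{proof}
It is enough to treat radii of the form $\rho=d(v,i)$. Create the corresponding ball requests with stretch $\kappa$. We introduce an {\em expert} for each request $j$ and for each facility $i$, with the following gains in $[-1,1]$:
\[
g_j(S)=\mathbf 1[S\cap N_j=\emptyset]-\bigl(1-y(B_j)\bigr)^+,
\qquad
g_i(S)=\mathbf 1[i\in S]-y_i.
\]
Given a probability distribution on the experts, we use its values as the weights $w_j$ and the opening costs $c_i$. The expected gain of a set $S$ is then $\val(S)-\lp(y)$. By Theorem~\ref{thm:weighted}, we can find $S\in\calI$ for which this is at most $\epsilon/2$.

We now run the multiplicative weights method, answering each of its distributions in this way. With $E$ experts, $T$ steps and parameter $\beta\le1/2$, the method guarantees that the average gain of every expert exceeds the average expected gain by at most $\beta+(\ln E)/(\beta T)$ \cite{ahk}. Take $\beta=\epsilon/4$ and $T=\lceil16\epsilon^{-2}\ln E\rceil$. Then every expert has average gain at most $\epsilon$, so the uniform distribution on the $T$ sets is as required. The last claim follows by letting $\epsilon\to0$, because the distributions on $\calI$ form a compact set.
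\end{proof}

In particular, suppose that $v$ is fractionally assigned by numbers $0\le x_{vi}\le y_i$ with $\sum_ix_{vi}=1$. For $\epsilon=0$ we get $\Pr[d(v,S)/\kappa>\rho]\le\sum_{i:\,d(v,i)>\rho}x_{vi}$ for all $\rho$. Thus $\mathbb E[f(d(v,S)/\kappa)]\le\sum_ix_{vi}f(d(v,i))$ for every nondecreasing function $f$. The distribution does not depend on $f$.

\section{The Matroid Clustering Problem}
\label{sec:clustering}

We now turn to the objective (\ref{eq:cost}). The input lists the opening costs and the values of each $f_v$ at $\infty$ and at the distances $d(v,i)$, $i\in F$. We call these the {\em input values}. They are rational or infinite, and we assume that $\opt=\min_{O\in\calI}\cost(O)$ is finite.

\subsection{Arbitrary Service Costs}

The idea is to write each $f_v$ as a sum of step functions and to create one request for each step.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an instance of matroid clustering and $0<\epsilon\le1$, runs in time polynomial in the input size and $1/\epsilon$ and returns $S\in\calI$ with
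\[
c(S)+\sum_{v\in C}f_v\bigl(d(v,S)/\kappa\bigr)\le(1+\epsilon)\opt.
\]
\end{theorem}

\begin{proof}
For a client $v$, let $\rho_{v,1}<\cdots<\rho_{v,m_v}$ be its distinct distances to the facilities, and let $\rho_{v,m_v+1}=\infty$. For $S\in\calI$, let $a(v,S)$ be the smallest index $a$ with $d(v,S)\le\kappa\rho_{v,a}$. Define
\[
\Phi(S)=c(S)+\sum_{v\in C}f_v(\rho_{v,a(v,S)}).
\]
Each term of this sum is an input value. Since $f_v$ is nondecreasing, it suffices to find $S$ with $\Phi(S)\le(1+\epsilon)\opt$.

Suppose first that we know a number $Z>0$ with $\opt\le Z$. Let $\tilde f_v=\min\{f_v,2Z\}$ and $\tilde c_i=\min\{c_i,2Z\}$. For each $v$ and each $a\le m_v$, create a ball request with center $v$, radius $\rho_{v,a}$, stretch $\kappa$ and weight
\[
\tilde f_v(\rho_{v,a+1})-\tilde f_v(\rho_{v,a}).
\]
The total weight is at most $2Z|C|$. We order the requests by radius and apply Theorem~\ref{thm:weighted} with the opening costs $\tilde c$ and $\eta=\epsilon Z/2$. This takes polynomial time. Let $S$ be the result.

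Put $L=\sum_v\tilde f_v(\rho_{v,1})$, and let $y$ be the indicator vector of an optimal solution $O$. The weights of each client telescope, so
\begin{align*}
L+\lp(y)&=\tilde c(O)+\sum_v\tilde f_v(d(v,O))\le\opt,\\
L+\val(S)&=\tilde c(S)+\sum_v\tilde f_v(\rho_{v,a(v,S)}).
\end{align*}
The second quantity is therefore at most $\opt+\epsilon Z/2<2Z$. None of its terms can have been capped, so it equals $\Phi(S)$. We conclude that
\begin{equation}\label{eq:phi}
\Phi(S)\le\opt+\epsilon Z/2.
\end{equation}

It remains to choose $Z$. We try $Z=1$ and all numbers $2^hb$, where $b$ is a positive finite input value and $0\le h\le\lceil\log_2(|C|+|F|)\rceil$. We return the set with the smallest $\Phi$.

If $\opt>0$, the largest term $b$ of $\cost(O)$ satisfies $b\le\opt\le(|C|+|F|)b$. So some trial has $\opt\le Z\le2\,\opt$, and (\ref{eq:phi}) gives the theorem. If $\opt=0$, consider the trial in which $Z$ is the smallest positive finite input value, or $1$ if there is none. Then (\ref{eq:phi}) forces every term of $\Phi(S)$ to be zero.
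\end{proof}

\subsection{Norms and Distance Limits}

Let client $v$ have a weight $\omega_v\ge0$ and a distance limit $R_v\in[0,\infty]$. Take $f_v(x)=\omega_vx^q$ for finite $x\le R_v$, and $f_v(x)=\infty$ otherwise. Theorem~\ref{thm:main}, with $\epsilon$ rescaled, gives the following.

\begin{corollary}\label{cor:norm}
Fix an integer $q\ge1$ and $\epsilon>0$. Suppose that some nonempty $O\in\calI$ has $d(v,O)\le R_v$ for all $v$. In polynomial time we can find $S\in\calI$ such that $d(v,S)\le\kappa R_v$ for all $v$, and
\[
\Bigl(\sum_v\omega_vd(v,S)^q\Bigr)^{1/q}\le(\kappa+\epsilon)\Bigl(\sum_v\omega_vd(v,O)^q\Bigr)^{1/q}
\]
for every such $O$.
\end{corollary}

In the {\em ordered matroid median} problem, there are $n=|C|$ numbers $\gamma_1\ge\cdots\ge\gamma_n\ge0$, with $\gamma_1>0$. The cost of a solution is $\sum_\ell\gamma_\ell x_\ell$, where $x_1\ge\cdots\ge x_n$ are the sorted service distances. Both \mcenter\ and matroid median are special cases. We reduce the problem to Theorem~\ref{thm:main} by the threshold guessing method of Chakrabarty and Swamy \cite{csw}, which we include for completeness.

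\begin{theorem}\label{thm:ordered}
For every fixed $\epsilon>0$, ordered matroid median has a deterministic polynomial time $(\kappa+\epsilon)$-approximation.
\end{theorem}

\begin{proof}
Assume that $\epsilon\le1$ is rational. Let $\tp_\ell(x)$ be the sum of the $\ell$ largest entries of a vector $x$, and let $\mu_\ell=\gamma_\ell-\gamma_{\ell+1}\ge0$, with $\gamma_{n+1}=0$. The objective is $\|x\|=\sum_\ell\mu_\ell\tp_\ell(x)$.

For any $t\geq 0$ we have $\tp_\ell(x)\le\ell t+\sum_v(x_v-t)^+$. Given numbers $t_1,\ldots,t_n\ge0$, put $K=\sum_\ell\mu_\ell\ell t_\ell$ and $f(z)=\sum_\ell\mu_\ell(z-t_\ell)^+$, with $f(\infty)=\infty$. Then
\begin{equation}\label{eq:proxy}
\|x\|\le K+\sum_vf(x_v)\qquad\text{for all }x\ge0.
\end{equation}

Let $x^*$ be the sorted distance vector of an optimal solution. We next find numbers $t_\ell$ for which (\ref{eq:proxy}) is nearly tight at $x^*$. Let $\ell'$ be the largest number of the form $\lceil(1+\epsilon)^h\rceil$, $h\ge0$, that is at most $\ell$. Then $\ell'\le\ell\le(1+\epsilon)\ell'$. Let $G$ be the smallest integer with $(1+\epsilon)^{-G}\le\epsilon/n$. Define $t_\ell$ by rounding $x^*_{\ell'}$ up to the set $\{x^*_1(1+\epsilon)^{-g}:0\le g\le G\}$. Thus
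\[
x^*_{\ell'}\le t_\ell\le(1+\epsilon)x^*_{\ell'}+\epsilon x^*_1/n,
\]
and hence
\begin{align*}
\ell t_\ell+\sum_v(x^*_v-t_\ell)^+
&\le(1+\epsilon)^2\ell'x^*_{\ell'}+\epsilon x^*_1+\tp_{\ell'}(x^*)-\ell'x^*_{\ell'}\\
&\le(1+4\epsilon)\tp_\ell(x^*).
\end{align*}
Multiplying by $\mu_\ell$ and summing gives $K+\sum_vf(x^*_v)\le(1+4\epsilon)\|x^*\|$.

The numbers $t_\ell$ are determined by $x^*_1$, which is one of the input distances, and by a monotone sequence of $O(\epsilon^{-1}\log n)$ exponents from $\{0,\ldots,G\}$. There are $(n/\epsilon)^{O(1/\epsilon)}$ such sequences. For each choice we apply Theorem~\ref{thm:main} with $f_v=f$ and no opening costs, and we keep the best solution. For the right choice, the distance vector $x$ of the output satisfies, by (\ref{eq:proxy}),
\[
\|x\|/\kappa\le K+\sum_vf(x_v/\kappa)\le K+(1+\epsilon)\sum_vf(x^*_v)\le(1+\epsilon)(1+4\epsilon)\|x^*\|.
\]
Rescaling $\epsilon$ completes the proof.
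\end{proof}

\section{Concluding Remarks and Open Problems}

We showed that a stretch of $2+\sqrt5$ suffices for matroid clustering with arbitrary monotone service costs, while the known lower bound is $3$. Closing this gap is the main open problem. It is open already for \rmcenter\ with three demand values.

A smaller uniform stretch cannot come from compatibility alone. If $3\le\sigma<\kappa$, then $(\sigma-1)/(\sigma+1)<2/(\sigma-1)$. Two touching intervals on a line, whose radii have a ratio strictly between these numbers, then violate (C2) for suitably placed facilities. In terms of the auction, a request may pay for a facility while a slightly smaller request nearby is satisfied by a facility that is later displaced. When the smaller request pays in turn, the first payment becomes unnecessary. An algorithm that could take such payments back might reach the factor $3$.

It would also be useful to have a version of Theorem~\ref{thm:weighted} whose running time is polynomial in $\log(W/\eta)$. Finally, we do not know whether the factor in Theorem~\ref{thm:ordered} extends to all monotone symmetric norms.

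\end{document}
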